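\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ftop}{F_{\mathrm{top}}}

\begin{document}
\title{Thin sets that are nonsingular at infinity:\\ Quadratic and cubic covers beyond the polynomial sieve}
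\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integer points $\bx$ of height at most $B$ at which a polynomial $F(Y,X_1,\ldots,X_n)$ has an integer root, under a generic condition of nonsingularity at infinity. The expected exponent $n-1$ was known for covers of degree at least four. We reach it for cubic covers in every dimension, with a further power saving when $n\geq4$, and we prove an asymptotic formula for covers of the plane of degree at least three. For double covers of the plane, we lower the exponent $4/3$ of the square sieve to $9/8$. As an application, a generic polynomial with two parameters keeps its Galois group at all but $O(B^{9/8+\ep})$ specializations, and in degree at least three it stays irreducible at all but $O(B)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $n,d\geq2$, and let
\[F(Y,\bX)=Y^d+f_1(\bX)Y^{d-1}+\cdots+f_d(\bX)\in\Z[Y,X_1,\ldots,X_n]\]
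be absolutely irreducible. How often does a specialization of $F$ have an integer root? The specializations that do form a thin set of type II, with counting function
\[N(F,B)=\#\{\bx\in\Z^n\cap[-B,B]^n:\ F(y,\bx)=0\text{ for some }y\in\Z\}.\]
Bounds for $N(F,B)$ govern the quantitative forms of Hilbert's irreducibility theorem, and also the number of specializations at which a Galois group shrinks.

The theorem of Cohen and Serre \cite{Coh81,Ser97,BPW26b} states that
\begin{equation}\label{CS}
N(F,B)\ll_F B^{n-1/2}\log B .
\end{equation}
The exponent is attained by $Y^2-X_1$, but this polynomial involves only one of the $X_i$. When $F$ involves all of them in an essential way, the expected exponent is $n-1$, in analogy with Serre's question on projective thin sets. For $d\geq4$ this was proved for a wide class of $F$ in \cite{BCSSV25}. For $d=2,3$, apart from special shapes in many variables, the polynomial sieve and the determinant method have stopped at the respective exponents
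\begin{equation}\label{barriers}
n-1+\frac1{n+1}\qquad\text{and}\qquad n-2+\frac2{\sqrt d}.
\end{equation}
In the plane, the records have thus been $4/3$ for $d=2$ and $2/\sqrt3$ for $d=3$. We go below both exponents in \eqref{barriers}: for double covers of the plane, and for cubic covers in every dimension.

\subsection{Introducing polynomials that are nonsingular at infinity}
Let $\pi:Z\to\Pbb^n$ be the normalization of $\Pbb^n$ in the field $\Q(\bX)[Y]/(F)$, and let $H_\infty=\{X_0=0\}$ be the hyperplane at infinity.

\begin{defin}
We say that $F$ is {\bf nonsingular at infinity} if the scheme $D=\pi^{-1}(H_\infty)$ is smooth.
\end{defin}

In this case $Z$ is smooth along $D$. Since $D$ is ample, it is also geometrically connected, and hence geometrically irreducible.

Here is the main source of examples. Fix an integer $e\geq1$ with $\deg f_j\leq ej$ for all $j$. Give $Y$ weight $e$ and each $X_i$ weight $1$. Let $F^*(Y,X_0,\bX)$ be the weighted homogenization of $F$, and put $\Ftop=F^*(Y,0,\bX)$. We call $\Ftop$ \emph{nonsingular} if its partial derivatives have no common complex zero other than the origin. This is a nonempty Zariski open condition on the coefficients. When it holds, the hypersurface $F^*=0$ in the total space of $\mathcal O_{\Pbb^n}(e)$ has finitely many singular points, all of them affine. It is therefore normal and equal to $Z$, and $F$ is nonsingular at infinity. For instance, one may take $F=Y^d-f(\bX)$, where $d\mid\deg f$ and the leading form of $f$ is nonsingular.

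A line $\ell\subset\A^n$ is {\bf split} if it is defined over $\Q$ and the restriction of $F$ to $\ell$ has a root $Y\in\Q[\ell]$. Every integer point of a split line lies in the thin set. We write $H(\ell)$ for the largest absolute value of a coordinate of a primitive integer vector parallel to $\ell$.

\begin{thm}[Covers of the plane]\label{thm_plane}
Let $n=2$ and let $F$ be nonsingular at infinity. Put $\theta_2=9/8$, and $\theta_d=1/2+1/d$ for $d\geq3$. For every $\ep>0$, all but $O_{F,\ep}(B^{\theta_d+\ep})$ of the points counted by $N(F,B)$ lie on split lines. Moreover:
\begin{enumerate}[(i)]
\item If $d=2$, then $N(F,B)\ll_{F,\ep}B^{9/8+\ep}$.
\item If $d\geq3$, then $N(F,B)=c_FB+o(B)$. Here $c_F=2\sum_\ell H(\ell)^{-1}<\infty$, where the sum is over the split lines that contain an integer point.
\end{enumerate}
\end{thm}

In particular, if $f(X_1,X_2)$ has even degree and squarefree leading form, then $f$ is a perfect square at $O(B^{9/8+\ep})$ integer points of $[-B,B]^2$.

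\begin{thm}[Cubic covers]\label{thm_cubic}
Let $n\geq3$, $d=3$ and $e\geq2$, and suppose that $\Ftop$ is nonsingular. Then
\[N(F,B)\ll_F B^2\quad\text{if }n=3,\qquad N(F,B)\ll_F B^{n-1-1/300}\quad\text{if }n\geq4.\]
\end{thm}

The omitted case $e=1$ asks for integer points in a cube on a cubic hypersurface, which is a problem of type I. For $n\leq3$ the exponent $n-1$ cannot be lowered. Indeed, for general $g,g_1$ of degrees $e$ and $de-1$, the polynomial $Y^d-g^d-X_1g_1$ has nonsingular top part, and it has a root whenever $X_1=0$.

Theorem \ref{thm_plane} has the following consequence for Galois groups, for which Cohen's theorem gives the exponent $3/2$.

\begin{cor}\label{cor_Galois}
Let $F\in\Z[Y,X_1,X_2]$ be monic and separable in $Y$, with splitting field $\Omega$ and Galois group $G$ over $\Q(X_1,X_2)$. Suppose that the reduced branch curve of $\Omega$ in $\Pbb^2$ meets $H_\infty$ transversally. Let $G(\bx)$ be the Galois group of $F(Y,\bx)$ over $\Q$. Among the $\bx\in\Z^2\cap[-B,B]^2$:
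\begin{enumerate}[(i)]
\item $G(\bx)\simeq G$ with $O_{F,\ep}(B^{9/8+\ep})$ exceptions;
\item if $G$ has no subgroup of index $2$, there are only $O_F(B)$ exceptions;
\item if $\deg_YF\geq3$ and $G$ acts primitively on the roots, then $F(Y,\bx)$ is irreducible over $\Q$ with $O_F(B)$ exceptions.
\end{enumerate}
\end{cor}

The hypothesis holds whenever $\Ftop$ has a nonzero squarefree discriminant in $Y$, and so it holds generically.

\begin{rem}[What remains open]
We do not reach the exponent $n-1$ for double covers, and for those we prove nothing new when $n\geq3$. We do not treat covers that are ramified along $H_\infty$, such as $Y^2=f(\bX)$ with $\deg f$ odd. Our implied constants depend on $F$ in a way that we do not quantify.
\end{rem}

\subsection{The strategy}
An integer point of size $B$ lies within about $1/B$ of the divisor $D$. We exploit this in the spirit of Runge's method. Cut a neighbourhood of $D(\R)$ into cells of width $B^{-\mu}$ in the directions tangent to $D$. The integer points in a cell are also confined in the normal direction, and this costs no further subdivision. For $n=2$, about $B^{9/(4d)}$ cells suffice to place the points of each cell on a curve of bounded degree.

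The difficulty is that one curve may carry $B^{1/2}$ points, so a sum over all cells would give nothing. We prove that only boundedly many curves can be rich in points of a given cell. The proof uses a single determinant whose rows come from many curves. Each curve contributes divisibility by its own prime, while the archimedean saving comes from the whole surface. Applying this at every scale $\mu$ gives Theorem \ref{thm_plane}.

For cubic covers, a $p$-adic determinant in dimension $n$ suggests the exponent $3^{-1/n}n$, which is less than $n-1$ exactly when $n\geq6$. The cells close the gap for $n=3,4,5$. To turn this into a bound, we descend through subvarieties of every dimension, using Ramsey's theorem to keep control of the moduli.

\subsection{Outline of the paper}
Section \ref{sec_prelim} reviews earlier work and records three standard lemmas. Section \ref{sec_det} contains the two determinant estimates. We prove Theorem \ref{thm_plane} and Corollary \ref{cor_Galois} in \S\ref{sec_plane}, and Theorem \ref{thm_cubic} in \S\ref{sec_cubic}.

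\subsection{Notation and terminology}
We write $\|\bx\|=\max|x_i|$ and $a_+=\max(a,0)$, and we let $L=\pi^*\mathcal O(1)$. Let $W\subset\A^{n+1}$ be the hypersurface $F=0$. We also use $\pi$ for the projection $W\to\A^n$. An integer point $P=(y,\bx)$ of $W$ with $\|\bx\|\leq B$ has $|y|\ll B^e$.

Subvarieties are taken over $\Qb$. For an irreducible $V\subset W$, we write $\deg V$ for its degree in $\A^{n+1}$, and
\[\delta(V)=\deg\pi(V)\cdot[\Qb(V):\Qb(\pi(V))].\]
Implied constants may depend on $F$, on $\ep$, and on a bound $\Delta$ for the degrees of the subvarieties under discussion, but not otherwise on those subvarieties. We take $B$ large in terms of all other parameters. Our determinants involve a large fixed integer $k$, and the $O$-terms in their exponents are uniform in $k$.

\section{Previous literature and preliminaries}\label{sec_prelim}

\subsection{Earlier bounds for thin sets of type II}
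We refer to \cite{BPW26a} for a survey. The first exponent in \eqref{barriers} descends from Heath-Brown's square sieve \cite{HB84}. It was developed for nonsingular covers by Munshi, Bonolis and Pierce \cite{Mun09,Bon21,BP24}. It was extended to generic classes that allow singularities by Bonolis, Pierce and Woo \cite{BPW25}, and by Bonolis, Santens and Woo \cite{BSW26}. For cyclic covers $Y^d=f(\bX)$ with nonsingular leading form, Heath-Brown and Pierce \cite{HBP12} reach the exponent $n-1$ when $n\geq10$, and pass it for larger $n$.

The second exponent in \eqref{barriers}, and the exponent $n-1$ for $d\geq4$, are due to Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV25}. They assume only that $\Ftop$ is absolutely irreducible, and they apply Salberger's global determinant method \cite{Sal23} to surfaces. Huang and Liu \cite{HL26} have recently announced the uniform dimension growth bound for projective varieties of degree three, which concerns thin sets of type I. For Galois groups, Castillo and Dietmann \cite{CD17} bound the number of specializations with a given group of index $m$ by $B^{n-1+1/m+\ep}$.

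\subsection{Relation to the determinant method}
The real and $p$-adic determinant methods are due to Bombieri and Pila \cite{BP89} and to Heath-Brown \cite{HB02}. The closest precedent for our cells is Heath-Brown's work \cite{HB09} on the representations of a fixed integer by a ternary form, in which he covers a plane curve by real patches; see also Marmon \cite{Mar11}. The idea in \S\ref{sec_descent} of comparing auxiliary varieties for moduli that differ in one prime is Salberger's \cite{Sal23}. To our knowledge, Proposition \ref{prop_rich} and its use across scales are new.

\subsection{Useful lemmas}
There are $\binom{k+j}{j}$ exponents $\alpha\in\Z_{\geq0}^j$ with $|\alpha|\leq k$, and each coordinate $\alpha_i$ has average $k/(j+1)$ over them.

\begin{lem}\label{lem_weights}
Let $\omega_1,\ldots,\omega_j,\delta>0$. Any $M\geq\delta k^j/j!$ distinct exponents $\alpha\in\Z_{\geq0}^j$ satisfy
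\[\sum_\alpha\omega\cdot\alpha\geq M\Big(\frac j{j+1}(\delta\omega_1\cdots\omega_j)^{1/j}k-\frac12\sum_i\omega_i\Big).\]
\end{lem}
\begin{proof}
The cubes $\alpha+[0,1)^j$ are disjoint and have total volume $M$. Among subsets of the positive orthant of volume $M$, the integral of $\omega\cdot t$ is least on the simplex $\omega\cdot t\leq(j!\,\omega_1\cdots\omega_jM)^{1/j}$. There its mean is $j/(j+1)$ times its maximum.
\end{proof}

The next two lemmas come from \cite{HB02}.

\begin{lem}\label{lem_padic}
Suppose that $m$ rows of a square integer matrix have the form $(\Phi_l(z_i))_l$, where $z_i\in p\Z_p^j$ and $\Phi_l\in\Z_p[[T_1,\ldots,T_j]]$. Then the determinant is divisible by $p^\nu$, where $\nu$ is the least total degree of $m$ distinct monomials in $j$ variables. The divisors obtained from disjoint groups of rows multiply.
\end{lem}
\begin{proof}
Expand the $\Phi_l$ and apply the Cauchy--Binet formula to each $m\times m$ minor of these rows. Then use the Laplace expansion.
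\end{proof}

\begin{lem}\label{lem_height}
Let $E$ be an irreducible polynomial over $\Qb$ of degree at most $\Delta$, and let $\mathcal A$ be a set of integer zeros of $E$ of size $B^{O(1)}$. Then either some polynomial of degree at most $\Delta$ that is not divisible by $E$ vanishes on $\mathcal A$, or a scalar multiple of $E$ is primitive with integer coefficients of size $B^{O(1)}$.
\end{lem}
\begin{proof}
Evaluate the monomials of degree at most $\deg E$ on $\mathcal A$. If the first alternative fails, the kernel of this integer matrix is spanned by $E$. Now apply Cramer's rule.
\end{proof}

\section{Two determinant estimates}\label{sec_det}

\subsection{Cells at infinity}
Assume that $F$ is nonsingular at infinity, and let
\[\Scal=\{P=(y,\bx)\in W(\Z):\ B/2<\|\bx\|\leq B,\ \partial_YF(P)\neq0\}.\]
These are smooth points of $W$, so we may regard them as points of $Z(\Q)$.

Given a point of $D(\R)$, choose $i$ with $X_i\neq0$ there, and put $u=X_0/X_i$. This is a local equation for the smooth divisor $D$. It therefore extends to a system of local analytic coordinates $(w,u)=(w_1,\ldots,w_{n-1},u)$ that are real on real points. On a small closed polydisc in these coordinates, the functions $X_l/X_i$ are holomorphic. So is $u^eY$, because it is integral over them.

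Finitely many of the concentric polydiscs of one quarter the radius cover a neighbourhood of $D(\R)$ in $Z(\R)$. By compactness, when $B$ is large each $P\in\Scal$ lies in one of them, and we assign $P$ to one such chart. In that chart, $u(P)=1/x_i\asymp\pm B^{-1}$.

For $\mu\geq0$, a {\bf cell of level $\mu$} is the set of $P\in\Scal$ that are assigned to a given chart and whose $w$-coordinate lies in a given dyadic cube of side $2^{-\lceil\mu\log_2B\rceil-m_0}$. Here $m_0$ is a constant such that $2^{-m_0}$ is less than one eighth of the radius of every chart. The cells have three evident properties.
\begin{itemize}
\item There are $O(B^{(n-1)\mu})$ cells of level $\mu$.
\item Cells of different levels are nested.
\item If $\mu\leq1$, the points $\bx$ of a cell of level $\mu$ lie within $O(B^{1-\mu})$ of a line through the origin. This holds because the ratios $X_l/X_i$ vary by $O(B^{-\mu})$ on the cell.
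\end{itemize}

Let $\Mcal_k$ be the set of monomials $Y^l\bX^\alpha$ with $0\leq l<d$ and $|\alpha|\leq k$. These are linearly independent on $W$. Put $c=e(d-1)$.

\begin{lem}\label{lem_real}
Evaluate the $M=d\binom{k+n}n$ monomials of $\Mcal_k$ at $M$ points of one cell of level $\mu$. The resulting determinant has absolute value at most $B^{M(\lambda k+O(1))}$, for either of the following choices:
\begin{enumerate}[(i)]
\item $\lambda=1-\frac n{n+1}(d\mu^{n-1})^{1/n}$, if $\mu>0$;
\item $\lambda=\frac{n-(n-1)\kappa}{n+1}$, if $\kappa:=\mu d^{1/(n-1)}\leq1$.
\end{enumerate}
\end{lem}
\begin{proof}
In the chart we have $Y^l\bX^\alpha=u^{-k-c}\phi_{l,\alpha}$, where $\phi_{l,\alpha}$ is holomorphic and divisible by $u^{k-|\alpha|}$. Removing the factor $u^{-k-c}$ from every row costs at most $B^{M(k+c)}$.

Expand each $\phi_{l,\alpha}$ about $(w_0,0)$, where $w_0$ is the $w$-coordinate of a point of the cell. By the Cauchy--Binet formula, the remaining determinant is a sum over sets of $M$ distinct monomials $(w-w_0)^au^b$. Give such a monomial the weight $\mu|a|+b$. By Cauchy's estimates and the choice of $m_0$, the sum converges absolutely and is $O_k(B^{-\nu})$, where $\nu$ is the least total weight of a set that contributes. Lemma \ref{lem_weights} gives $\nu\geq M(\frac n{n+1}(d\mu^{n-1})^{1/n}k-O(1))$, which proves (i).

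For (ii), the divisibility of the $\phi_{l,\alpha}$ shows that a contributing set has $\sum b\geq\sum_{l,\alpha}(k-|\alpha|)=Mk/(n+1)$. Write
\[\mu|a|+b=\kappa\big(d^{-1/(n-1)}|a|+b\big)+(1-\kappa)b,\]
and apply Lemma \ref{lem_weights} to the first term. We obtain $\nu\geq M(\frac{\kappa n+1-\kappa}{n+1}k-O(1))$, as required.
\end{proof}

\subsection{Cutting a subvariety}

\begin{lem}\label{lem_cut}
Let $V\subsetneq W$ be irreducible of dimension $j\geq1$, with $\deg V\leq\Delta$ and $\delta=\delta(V)$. Fix $0\leq\mu\leq1$ and
\[\sigma>\Big(1-\frac{j-1}j\mu\Big)\delta^{-1/j}.\]
Let $\Tcal$ be a set of integer points of $V$ such that each $\bx$ has $\|\bx\|\leq B$ and lies within $O(B^{1-\mu})$ of a fixed line through the origin.

Then there is a polynomial $J\in\Z[Y,\bX]$, of degree $O(1)$ and with coefficients $B^{O(1)}$, which is not identically zero on $V$ and has the following property. For every squarefree $q\geq B^\sigma$ and every residue class $\xi$ modulo $q$, the points $P\in\Tcal\cap\xi$ with $\gcd(J(P),q)=1$ lie on a hypersurface of degree $O(1)$ that does not contain $V$.
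\end{lem}
\begin{proof}
Choose linear forms $z=(z_1,\ldots,z_j)$ in $\bX$ such that $\{X_0=z_1=\cdots=z_j=0\}$ misses the projective closure of $\pi(V)$. Then $[\Qb(V):\Qb(z)]=\delta$. Next choose a linear form $b$ in $(Y,\bX)$ that generates this extension. Each choice requires only that a nonzero polynomial of degree $O(1)$ in the coefficients does not vanish. In the first case this is a Chow form, and in the second it is a product of differences of conjugates. So we may take all the coefficients to be integers of size $O(1)$.

The image of $V$ under $(b,z)$ is an irreducible hypersurface $E=0$, with $\deg E\leq\Delta$ and $\deg_bE=\delta$. Apply Lemma \ref{lem_height} to the image of $\Tcal$. In the first alternative we are done, with $J=1$. In the second, normalize $E$ as in that lemma and take $J=\partial_bE$.

Evaluate the $M=\delta\binom{k+j}j$ monomials $b^lz^\alpha$, with $l<\delta$ and $|\alpha|\leq k$, at $M$ points of $\Tcal\cap\xi$ at which $J$ is prime to $q$. For each $p\mid q$, Hensel's lemma expresses $b$ at these points as a single power series over $\Z_p$ in $z-z(P_1)$, where $P_1$ is one of the points. By Lemmas \ref{lem_padic} and \ref{lem_weights}, the determinant is divisible by $q^\nu$, with
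\[\nu\geq M\Big(\frac j{j+1}\delta^{1/j}k-O(1)\Big).\]

A real orthogonal change of the variables $z$ changes the determinant only by a sign. After a suitable such change, $z_1\ll B$ and $z_2,\ldots,z_j\ll B^{1-\mu}$ on $\Tcal$. Hence the determinant has absolute value at most
\[B^{M\left(\frac{j-(j-1)\mu}{j+1}k+O(1)\right)}.\]
By the hypothesis on $\sigma$, it vanishes once $k$ is a large enough constant. So the evaluation matrix of all the points in question has rank less than $M$. A nonzero vector in its kernel gives the required hypersurface, since the monomials $b^lz^\alpha$ are linearly independent on $V$.
\end{proof}

\section{Covers of the plane}\label{sec_plane}

Throughout this section, $n=2$ and $F$ is nonsingular at infinity.

\subsection{Step 1: one curve}

\begin{lem}\label{lem_curve}
Let $C\subset W$ be an irreducible curve with $\deg C\leq\Delta$.
\begin{enumerate}[(i)]
\item If $\delta(C)\geq2$, then $C$ has $O(B^{1/2+\ep})$ integer points with $\|\bx\|\leq B$.
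\item Let $\gamma\geq\ep$, and let $\Tcal\subset C\cap\Scal$ have at least $B^{\gamma+\ep}$ points. Then there are a prime $p\geq B^\gamma$ and a subset of $\gg B^\ep$ points of $\Tcal$ on which $y,x_1,x_2$ are given by fixed power series over $\Z_p$ in one parameter belonging to $p\Z_p$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem_height} and B\'ezout's theorem, either $C$ has $O(1)$ integer points with $\|\bx\|\leq B$, or $\pi(C)$ has a primitive equation $E\in\Z[X_1,X_2]$ with coefficients $B^{O(1)}$. We may assume the latter. Then the integer points of $C$ occupy $O(p)$ classes modulo any prime $p$.

Let $J$ be an integer polynomial of degree $O(1)$, with coefficients $B^{O(1)}$, that is not identically zero on $C$. It vanishes at $O(1)$ points of $C$. At each other point under consideration, $J(P)$ has $O(1)$ prime factors exceeding $B^\ep$. So for $\gamma\geq\ep$ we can fix $O(1)$ primes in $[B^\gamma,2B^\gamma]$ such that, for each of these points, at least one of the primes does not divide $J(P)$.

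For (i), take $\gamma=1/2+\ep$, and take $J$ from Lemma \ref{lem_cut} with $j=1$ and $\mu=0$. Each of the $O(B^\gamma)$ classes then contains $O(1)$ points with $p\nmid J(P)$.

For (ii), take $J=\partial_YF\cdot\partial_{X_i}E$, where $\partial_{X_i}E\neq0$. For one of the primes $p$, some class contains $\gg B^\ep$ points of $\Tcal$ with $p\nmid J(P)$. Apply Hensel's lemma, first to $E$ and then to $F$.
\end{proof}

\subsection{Step 2: many curves in one cell}
For $\mu>0$ define
\[\gamma(\mu)=\big(\tfrac32-\sqrt{d\mu}\big)_++\ep .\]

\begin{prop}\label{prop_rich}
Fix $\mu>0$ and a cell of level $\mu$. Only $O(1)$ irreducible curves $C\subset W$ with $\deg C\leq\Delta$ and $\delta(C)\geq2$ contain at least $B^{\gamma(\mu)+\ep}$ points of the cell.
\end{prop}
\begin{proof}
Let $k$ be a large constant, and put $M=d\binom{k+2}2$ and $T=\lceil d(k+c)/2\rceil+1$. Suppose that $C_1,\ldots,C_T$ are distinct curves with the stated properties. Each contains smooth points of $W$, so it lifts to a curve in $Z$, of degree $\delta(C_t)\geq2$ with respect to $L$. Let $M_t$ be the dimension of the restriction of the span of $\Mcal_k$ to $C_1\cup\cdots\cup C_t$. Put $M_0=0$ and $m_t=M_t-M_{t-1}$.

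We first bound $M_t$ from below. Let $r_m$ be the dimension of the space of sections of $L^m$ that vanish on $C_1,\ldots,C_t$. Let $\Lambda\subset Z$ be the preimage of a general line. By Bertini's theorem, $\Lambda$ is a smooth irreducible curve. It has degree $d$, and it meets $C_1\cup\cdots\cup C_t$ in at least $2t$ distinct points. Restricting sections to $\Lambda$ therefore gives
\[r_m-r_{m-1}\leq(dm-2t+1)_+,\qquad r_{-1}=0.\]
The elements of $\Mcal_k$ are sections of $L^{k+c}$. Hence $M_T=M$, and for every $t$,
\[M-M_t\leq r_{k+c}\leq\tfrac d2\,(k-2t/d)_+^2+O(k).\]

Put $a_t=2(k-2t/d)_+$. This sequence is nonincreasing, and $a_{T+1}=0$. Comparison with an integral gives
\[a_1+\cdots+a_t\leq\tfrac d2k^2-\tfrac d2(k-2t/d)_+^2\leq M_t+O(k).\]
By partial summation, $\sum m_ta_t\geq\sum a_t^2-O(k^2)$. Therefore
\[\sum_tm_t^2\geq2\sum_tm_ta_t-\sum_ta_t^2\geq\sum_ta_t^2-O(k^2)=\tfrac{2d}3k^3-O(k^2).\]
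Since $\sum m_t=M=\frac d2k^2+O(k)$, it follows that
\begin{equation}\label{triangular}
\sum_t\binom{m_t}2\geq M\big(\tfrac23k-O(1)\big).
\end{equation}

For each $t$, apply Lemma \ref{lem_curve}(ii) to the points of the cell on $C_t$. This gives a prime $p_t\geq B^{\gamma(\mu)}$ and a set $\Tcal_t$ of $\gg B^\ep$ points. By B\'ezout's theorem, an element of the span of $\Mcal_k$ that vanishes on $\Tcal_t$ vanishes on $C_t$. So evaluation at the points of $\Tcal_1\cup\cdots\cup\Tcal_t$ has rank $M_t$. We can therefore choose, successively, $m_t$ points from $\Tcal_t$ so that the determinant of $\Mcal_k$ at all $M$ chosen points is nonzero.

By Lemma \ref{lem_padic} with $j=1$, this determinant is divisible by $\prod_tp_t^{\binom{m_t}2}$. All the points lie in one cell, so Lemma \ref{lem_real}(i) and \eqref{triangular} give
\[\gamma(\mu)\big(\tfrac23k-O(1)\big)\leq\big(1-\tfrac23\sqrt{d\mu}\big)k+O(1).\]
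But $\frac23\gamma(\mu)\geq1-\frac23\sqrt{d\mu}+\frac23\ep$. For large $k$ this is a contradiction.
\end{proof}

\subsection{Step 3: comparing the scales}
Let $N^{\mathrm{lin}}(B)$ count the integer points of $[-B,B]^2$ that lie on a split line containing at least two integer points of this box.

\begin{prop}\label{prop_scales}
We have $N(F,B)=N^{\mathrm{lin}}(B)+O(B^{\theta_d+\ep})$.
\end{prop}
\begin{proof}
A curve $C\subset W$ with $\delta(C)=1$ is the graph of a polynomial of degree at most $e$ over a line. If it contains more than $e+1$ integer points with $\|\bx\|\leq B$, then both the line and the polynomial are defined over $\Q$. In that case these points are counted by $N^{\mathrm{lin}}(B)$. The points with $\partial_YF=0$ lie on finitely many fixed curves, and this observation and Lemma \ref{lem_curve}(i) dispose of them. By dyadic summation, it remains to treat $\Scal$.

Put $\mu^*=9/(4d)+\ep$. At this level, $\lambda<0$ in Lemma \ref{lem_real}(i). For a large constant $k$, every determinant in that lemma therefore vanishes. Hence each cell of level $\mu^*$ lies in the zero set of a nonzero element of the span of $\Mcal_k$, and so in $O(1)$ irreducible curves of degree $O(1)$. Assign to each $P\in\Scal$ one of the curves of its cell that passes through it, and call it $C_P$. The points with $\delta(C_P)=1$ that are not counted by $N^{\mathrm{lin}}(B)$ number $O(B^{\mu^*})$. From now on we assume that $\delta(C_P)\geq2$.

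Choose $O(1)$ levels $1/d=\mu_0<\mu_1<\cdots<\mu_s=\mu^*$, with gaps at most $\ep$. Say that $P$ is \emph{rich at level $\mu_i$} if $C_P$ contains at least $B^{\gamma(\mu_i)+\ep}$ points of the cell of level $\mu_i$ that contains $P$. Since $\gamma(\mu_0)=1/2+\ep$, Lemma \ref{lem_curve}(i) shows that no point is rich at level $\mu_0$. Since $\gamma(\mu^*)=\ep$, only $O(B^{\mu^*+2\ep})$ points fail to be rich at level $\mu^*$.

Every other point is, for some $i\geq1$, rich at level $\mu_i$ but not at level $\mu_{i-1}$. Fix $i$ and a cell of level $\mu_i$. By Proposition \ref{prop_rich}, such points of the cell have only $O(1)$ possible curves $C_P$. Each of these curves has fewer than $B^{\gamma(\mu_{i-1})+\ep}$ points in the enclosing cell of level $\mu_{i-1}$. Summing over the cells of level $\mu_i$, we obtain
\[\ll B^{\mu_i+\gamma(\mu_{i-1})+\ep}\leq B^{\mu_{i-1}+\gamma(\mu_{i-1})+2\ep}\]
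points. The function $\mu+\gamma(\mu)$ is convex, so its maximum on $[\mu_0,\mu^*]$ is attained at an endpoint. That maximum is at most
\[\max\Big\{\frac12+\frac1d,\ \frac9{4d}\Big\}+2\ep=\theta_d+2\ep.\]
Since $\ep$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Step 4: the split lines}

\begin{lem}\label{lem_lines}
There are $O(R^{2/d})$ split lines with $H(\ell)\leq R$.
\end{lem}
\begin{proof}
We may discard the finitely many lines on which the discriminant of $F$ vanishes. Every other split line lifts to a curve of degree one in $Z$, defined over $\Q$. This curve meets $D$ in a rational point lying above the direction of $\ell$. The cover $D\to H_\infty$ is geometrically irreducible of degree $d$. So only $O(R^{2/d})$ rational points of $H_\infty$ of height at most $R$ lift to $D(\Q)$ \cite[\S9.7]{Ser97}.

It remains to show that each direction occurs $O(1)$ times. The curves of degree one in $Z$ are parametrized by a projective Chow variety. Their images therefore form a closed subset $\Sigma$ of the dual plane. We have $H_\infty\notin\Sigma$, because $D$ is irreducible of degree $d\geq2$. The lines with a given direction form, together with $H_\infty$, a line in the dual plane. This line is not contained in $\Sigma$, so it meets $\Sigma$ in $O(1)$ points.
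\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_plane}]
The first assertion is contained in Proposition \ref{prop_scales}. A line with at least two integer points in $[-B,B]^2$ has $H(\ell)\leq2B$, and has at most $4B/H(\ell)$ such points. For $d=2$, Lemma \ref{lem_lines} gives $N^{\mathrm{lin}}(B)\ll B\log B$, which proves (i).

For $d\geq3$, the same lemma shows that $\sum_\ell H(\ell)^{-1}$ converges. It also shows that the lines with $H(\ell)>R$ contribute $O(BR^{2/d-1})$ to $N^{\mathrm{lin}}(B)$. A fixed line that contains an integer point contributes $2B/H(\ell)+O_\ell(1)$, and two lines share at most one point. Letting $B\to\infty$ and then $R\to\infty$ proves (ii), since $\theta_d<1$.
\end{proof}

\begin{proof}[Deduction of Corollary \ref{cor_Galois}]
For each proper subgroup $K\subset G$, choose a generator of $\Omega^K$ that is integral over $\Z[\bX]$. Let $F_K$ be its minimal polynomial, which has degree $[G:K]$. Discard the $O(B)$ points at which the discriminant of $F$ or of some $F_K$ vanishes. At any other $\bx$, the group $G(\bx)$, with its action on the roots, is identified with a decomposition group $K\subset G$. If $K\neq G$, then $F_K(Y,\bx)$ has a simple integer root. This root gives a smooth rational point of $F_K=0$, so $F_K$ is absolutely irreducible.

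The cover defined by $F_K$ is branched only over the branch curve of $\Omega$. Near a point where that curve meets $H_\infty$, choose analytic coordinates $(t,u)$ in which the two curves are $t=0$ and $u=0$. A normal cover that is unramified outside $t=0$ is locally a disjoint union of maps $(w,u)\mapsto(w^m,u)$. Hence $F_K$ is nonsingular at infinity.

Theorem \ref{thm_plane} now gives $N(F_K,B)\ll B^{9/8+\ep}$ in all cases, and $N(F_K,B)\ll B$ when $[G:K]\geq3$. This proves (i) and (ii). In (iii), a subgroup of index $2$ is normal and nontrivial, and hence transitive. So a reducible specialization has $[G:K]\geq3$.
\end{proof}

\section{Cubic covers}\label{sec_cubic}

We now assume the hypotheses of Theorem \ref{thm_cubic}. Thus $Z$ is the hypersurface $F^*=0$, and $W=Z\setminus D$. By adjunction, the anticanonical bundle of the smooth locus $Z^{\mathrm{sm}}$ is $L^{n+1-2e}$, and $n+1-2e\leq n-3$.

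\subsection{Step 1: lines and quadrics}
Call a line \emph{geometrically split} if the restriction of $F$ to it has a polynomial root over $\Qb$.

\begin{lem}\label{lem_geometry}
There is a nonzero $h\in\Z[\bX]$, divisible by the discriminant of $F$, with the following properties.
\begin{enumerate}[(i)]
\item For $1\leq R\leq2B$, the number of $\bx\in\Z^n$ with $\|\bx\|\leq B$ and $h(\bx)\neq0$ that lie on a geometrically split line with rational direction and $H(\ell)\leq R$ is $O(R^nB^{n-4}+R^{n-1}B)$.
\item Suppose that $V\subset W$ is irreducible of dimension $j\geq2$, is not contained in $h=0$, and maps birationally onto a quadric. Then $j\leq n-3$ and $j\leq(n+1)/2$.
\item If $n\geq4$, the restriction of $F$ to any hyperplane is absolutely irreducible.
\end{enumerate}
\end{lem}
\begin{proof}
We use two standard facts about rational curves on a smooth variety in characteristic zero \cite[\S II.3]{Kol96}. First, there is a dense open set such that every rational curve of bounded degree that meets it is free. Second, the free curves of anticanonical degree $m$ through a given point form a family of dimension $m-2$, and there are none if $m<2$. Let $U\subset Z^{\mathrm{sm}}$ be such an open set for curves of degree at most $2$. Choose $h$ to be divisible by the discriminant and to vanish on $\pi(W\setminus U)$.

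(i) Fix a direction $v$. A geometrically split line with this direction lifts to a curve in $Z$ through one of the at most three points above $v$. For $O(1)$ such lines, the lift passes through a singular point of $Z$. These lines contain $O(B/H(v))$ integer points of the box.

For any other such line not contained in $h=0$, the lift is free, of anticanonical degree at most $n-3$. These lifts move in a family of dimension at most $n-5$, so they sweep out a set of dimension at most $n-4$. The closure of this set has degree $O(1)$, since it varies in a constructible family with $v$. It therefore contributes $O(B^{n-4})$ points. Summing over the directions of height at most $R$ gives (i).

For the other parts, we make an observation. Suppose that $F^*=\sum_{i=1}^ra_ib_i$, with $a_i,b_i$ nonconstant weighted forms. Then
\begin{equation}\label{strength}
2r\geq n+1 .
\end{equation}
Indeed, the common zeros of all the $a_i$ and $b_i$ in $\A^{n+2}$ form a set of dimension at least $n+2-2r$, on which the gradient of $F^*$ vanishes. This set meets $X_0=0$ only at the origin, since $\Ftop$ is nonsingular. So its dimension is at most $1$.

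(ii) Let $Q\subset\Pbb^{j+1}$ be the closure of $\pi(V)$. An irreducible quadric is normal, so the closure of $V$ maps isomorphically onto $Q$. Choose $P\in V$ above a smooth point of $Q$, with $h(P)\neq0$. General planes in $\Pbb^{j+1}$ through $\pi(P)$ cut out a family of smooth conics in $Q$, of dimension $2(j-1)$. Their lifts avoid the finitely many singular points of $Z$ and pass through $P$, so they are free. Their anticanonical degree is at most $2(n-3)$. Hence $2(j-1)\leq2(n-3)-2$, which gives $j\leq n-3$.

Next, $Y$ restricts to a section of $\mathcal O_Q(e)$, which is given by a form $g$. So $F^*$ lies in the ideal generated by $Y-g$, one quadratic form and $n-j-1$ linear forms. Now \eqref{strength} with $r\leq n-j+1$ gives $2j\leq n+1$.

(iii) A reducible monic cubic has a root. In that case $F^*$ would lie in an ideal generated by $Y-g$ and one linear form, contrary to \eqref{strength}.
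\end{proof}

\subsection{Step 2: choosing the parameters}
We choose $\mu$ and $\sigma$ as in the following table, in which $\kappa=3^{1/(n-1)}\mu$. The numerical entries in the last four rows are rounded up. In row (C), the maximum is over $j=1$ and the values of $j$ allowed by Lemma \ref{lem_geometry}(ii).
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|cccc}
 & n=3 & n=4 & n=5 & n\geq6\\ \hline
\mu & 2/9 & 1/6 & 1/8 & 0\\
\sigma & 0.516 & 0.623 & 0.698 & 3^{-1/n}+\frac1{4000n}\\ \hline
\text{(A)}\ \ (1-\frac{n-1}n\kappa)3^{-1/n} & 0.5155 & 0.6229 & 0.6971 & 3^{-1/n}\\
\text{(B)}\ \ \max_{1\leq j<n}(1-\frac{j-1}j\mu)3^{-1/j} & 0.5133 & 0.6164 & 0.6887 & 3^{-1/(n-1)}\\
\text{(C)}\ \ \max_j(1-\frac{j-1}j\mu)2^{-1/j} & 0.5 & 0.5 & 0.6630 & \leq4^{-1/(n+1)}\\
\text{(D)}\ \ (n-1)\mu+n\sigma & 1.9925 & 2.992 & 3.99 & \leq n-1.0036
\end{array}
\]
In every column, $\sigma$ exceeds the entries (A), (B) and (C), and the entry (D) is less than $n-1-1/300$. For the last column, we use that $4^n>3^{n+1}$, and that $n(1-3^{-1/n})$ increases with $n$ and exceeds $1.0039$ at $n=6$.

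Put $R=2B^{1-\sigma}$. Remove from $\Scal$ the points with $h(\bx)=0$ and the points counted in Lemma \ref{lem_geometry}(i). Let $\Tcal$ be the set of remaining points in one cell of level $\mu$.

\begin{lem}\label{lem_all_cut}
For every irreducible $V\subset W$ of positive dimension with $\deg V\leq\Delta$, the conclusion of Lemma \ref{lem_cut} holds for the set $\Tcal\cap V$.
\end{lem}
\begin{proof}
Suppose first that $V=W$, and take $J=\partial_YF$. Consider the determinant of $\Mcal_k$ at $M$ points of $\Tcal\cap\xi$ at which $J$ is prime to $q$. By Hensel's lemma and Lemmas \ref{lem_padic} and \ref{lem_weights}, it is divisible by $q^\nu$, with $\nu\geq M(\frac n{n+1}3^{1/n}k-O(1))$. Lemma \ref{lem_real}(ii) and row (A) show that it vanishes for a large constant $k$. This gives the required hypersurface.

Now let $V\neq W$. We may assume that $V$ is not contained in $h=0$. If $\delta(V)\geq3$, apply Lemma \ref{lem_cut} and row (B). If $V$ maps birationally onto a quadric, apply Lemma \ref{lem_cut}, Lemma \ref{lem_geometry}(ii) and row (C).

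In the remaining cases, $\pi(V)$ is a linear space and $V$ has degree $1$ or $2$ over it. Since $F$ is cubic, its restriction to $\pi(V)$ then has a root. So every line in $\pi(V)$ is geometrically split. Two distinct points $\bx\equiv\bx'\pmod q$ of the box in $\pi(V)$ would span such a line, with $H(\ell)\leq2B/q\leq R$. The points on these lines have been removed. Hence the points of $\Tcal\cap V\cap\xi$ share a single value of $\bx$, and we may take $J=1$ and a suitable hyperplane.
\end{proof}

We write $J_V$ for the polynomial supplied by this lemma, and $g_{V,\xi}=0$ for the hypersurface.

\subsection{Step 3: descent through subvarieties}\label{sec_descent}
An auxiliary variety constructed from a modulus $q$ may be singular modulo the primes dividing $q$, and then Lemma \ref{lem_all_cut} cannot be applied to it with the same modulus. We therefore vary the modulus. If the variety changes, we can pass to an intersection. If it does not, we can choose a modulus for which the lemma applies.

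\begin{prop}\label{prop_descent}
We have $\#\Tcal\ll B^{n\sigma+\ep}$.
\end{prop}
\begin{proof}
Fix a small $\eta>0$, and put $s_j=\lceil\sigma/\eta\rceil+n-j$. All primes in this proof lie in $[B^\eta,2B^\eta]$. For a set $I$ of primes, let $q_I$ be their product.

For $j=n,n-1,\ldots,0$, we shall attach to each set $I$ of $s_j$ primes and each class $\xi$ modulo $q_I$ a list $\Lcal_j(\xi)$. It consists of $O(1)$ irreducible subvarieties of $W$, each of dimension at most $j$ and degree $O(1)$. We say that $I$ \emph{captures} $P$ if $P$ lies on a member of $\Lcal_j(P\bmod q_I)$. The lists will have the following property.
\begin{quote}
$(*_j)$\quad For each $m$ there is a constant $K_j(m)$, independent of $B$, such that for every $P\in\Tcal$, any set of $K_j(m)$ primes has a subset of size $m$ all of whose subsets of size $s_j$ capture $P$.
\end{quote}
The choice $\Lcal_n(\xi)=\{W\}$ satisfies $(*_n)$.

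Suppose that $\Lcal_j$ has been constructed, with $j\geq1$. Let $I'$ be a set of $s_j+1$ primes and let $\xi$ be a class modulo $q_{I'}$. Let $\mathcal U$ be the union of the lists $\Lcal_j(\xi\bmod q_I)$ over the subsets $I\subset I'$ of size $s_j$. Define $\Lcal_{j-1}(\xi)$ to consist of:
\begin{itemize}
\item the members of $\mathcal U$ of dimension less than $j$;
\item the components of $V\cap V'$, for distinct $V,V'\in\mathcal U$ of dimension $j$;
\item the components of $V\cap\{J_V\,g_{V,\xi}=0\}$, for $V\in\mathcal U$ of dimension $j$.
\end{itemize}
By B\'ezout's theorem, these are $O(1)$ varieties of degree $O(1)$.

To prove $(*_{j-1})$, fix $P\in\Tcal$. By $(*_j)$, we may work inside a set of primes, of any prescribed constant size, all of whose subsets $I$ of size $s_j$ capture $P$. For each such $I$, choose a member $V(I)$ of $\Lcal_j(P\bmod q_I)$ through $P$. Colour a subset $I'$ of size $s_j+1$ red if it captures $P$, and blue otherwise. By Ramsey's theorem, it is enough to bound the size of a set $\mathcal P$ all of whose subsets of size $s_j+1$ are blue.

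If $I'$ is blue, then the varieties $V(I)$ with $I\subset I'$ all have dimension $j$ and coincide. Otherwise one of the first two kinds of member of $\Lcal_{j-1}$ would contain $P$. Any two subsets of $\mathcal P$ of size $s_j$ are joined by a sequence of single exchanges. Hence $V(I)=V$ is independent of $I\subset\mathcal P$.

We have $J_V(P)\neq0$, since otherwise a member of the third kind would contain $P$. As $|J_V(P)|\leq B^{O(1)}$, only $O(1)$ of our primes divide $J_V(P)$. If $\mathcal P$ were larger than a suitable constant, we could choose $I'\subset\mathcal P$ with $\gcd(J_V(P),q_{I'})=1$. Since $q_{I'}\geq B^\sigma$, Lemma \ref{lem_all_cut} would give $g_{V,\xi}(P)=0$ for $\xi=P\bmod q_{I'}$. Then $I'$ would be red, a contradiction. This proves $(*_{j-1})$.

Finally, fix one set of $K_0(s_0)$ primes. By $(*_0)$, each $P\in\Tcal$ is one of the $O(1)$ points in $\Lcal_0(P\bmod q_I)$, for one of $O(1)$ sets $I$. The points of $W(\Z)$ occupy at most $\prod_{p\in I}3p^n\ll q_I^n$ classes modulo $q_I$, and $q_I\ll B^{\sigma+(n+1)\eta}$. Taking $\eta$ small completes the proof.
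\end{proof}

\subsection{Step 4: Proof of Theorem \ref{thm_cubic}}
Sum Proposition \ref{prop_descent} over the $O(B^{(n-1)\mu})$ cells. By row (D), the total is $O(B^{n-1-1/300})$.

The points removed by Lemma \ref{lem_geometry}(i) number
\[\ll B^{n(1-\sigma)+n-4}+B^{(n-1)(1-\sigma)+1}.\]
In every column of the table, $n(1-\sigma)\leq1.51$. So the first exponent is less than $n-2$. The second is $1.968$ when $n=3$, and it is less than $2.51$ when $n\geq4$. Both terms are therefore $O(B^{n-1-1/300})$. After dyadic summation, we conclude that $O(B^{n-1-1/300})$ of the points counted by $N(F,B)$ have $h(\bx)\neq0$.

The hypersurface $h=0$ contains $O(B^{n-1})$ integer points of the box. This proves the theorem for $n=3$.

Now let $n\geq4$. An irreducible component of $h=0$ of degree at least $2$ contains $O(B^{n-3/2+\ep})$ integer points of the box, by Pila's theorem \cite{Pil95}. A hyperplane that is not defined over $\Q$ contains $O(B^{n-2})$. On a rational hyperplane, $F$ remains absolutely irreducible by Lemma \ref{lem_geometry}(iii). So \eqref{CS}, applied in $n-1$ variables, bounds its contribution by $O(B^{n-3/2}\log B)$. This completes the proof. \qed

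\begin{thebibliography}{BCSSV25}

\bibitem[BP89]{BP89} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989).

\bibitem[Bon21]{Bon21} D. Bonolis, A polynomial sieve and sums of Deligne type, \emph{Int. Math. Res. Not.} (2021).

\bibitem[BP24]{BP24} D. Bonolis and L. B. Pierce, Application of a polynomial sieve: beyond separation of variables, \emph{Algebra Number Theory} 18 (2024).

\bibitem[BPW25]{BPW25} D. Bonolis, L. B. Pierce and K. Woo, Counting integral points in thin sets of type II: singularities, sieves, and stratification, arXiv:2505.11226.

\bibitem[BPW26a]{BPW26a} D. Bonolis, L. B. Pierce and K. Woo, Counting points in thin sets: a survey, arXiv:2603.23334.

\bibitem[BPW26b]{BPW26b} D. Bonolis, L. B. Pierce and K. Woo, Genuine and strongly genuine polynomials: with an application to the persistence of Galois groups under specialization, arXiv:2607.01969.

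\bibitem[BSW26]{BSW26} D. Bonolis, T. Santens and K. Woo, Integral points on thin sets of type II: a Galois-group-dependent polynomial sieve, arXiv:2612.18231.

\bibitem[BCSSV25]{BCSSV25} T. Buggenhout, R. Cluckers, P. Salberger, T. Santens and F. Vermeulen, Serre's question on thin sets in projective space, arXiv:2506.13471.

\bibitem[CD17]{CD17} A. Castillo and R. Dietmann, On Hilbert's irreducibility theorem, \emph{Acta Arith.} 180 (2017).

\bibitem[Coh81]{Coh81} S. D. Cohen, The distribution of Galois groups and Hilbert's irreducibility theorem, \emph{Proc. London Math. Soc.} 43 (1981).

\bibitem[HB84]{HB84} D. R. Heath-Brown, The square sieve and consecutive square-free numbers, \emph{Math. Ann.} 266 (1984).

\bibitem[HB02]{HB02} D. R. Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} 155 (2002).

\bibitem[HB09]{HB09} D. R. Heath-Brown, Sums and differences of three $k$th powers, \emph{J. Number Theory} 129 (2009).

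\bibitem[HBP12]{HBP12} D. R. Heath-Brown and L. B. Pierce, Counting rational points on smooth cyclic covers, \emph{J. Number Theory} 132 (2012).

\bibitem[HL26]{HL26} J. Huang and C. Liu, The dimension growth conjecture in degree three, arXiv:2612.12301.

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[Mar11]{Mar11} O. Marmon, Sums and differences of four $k$th powers, \emph{Monatsh. Math.} 164 (2011).

\bibitem[Mun09]{Mun09} R. Munshi, Density of rational points on cyclic covers of $\Pbb^n$, \emph{J. Th\'eor. Nombres Bordeaux} 21 (2009).

\bibitem[Pil95]{Pil95} J. Pila, Density of integral and rational points on varieties, \emph{Ast\'erisque} 228 (1995).

\bibitem[Sal23]{Sal23} P. Salberger, Counting rational points on projective varieties, \emph{Proc. London Math. Soc.} 126 (2023).

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Lectures on the Mordell--Weil Theorem}, 3rd ed., Vieweg, 1997.

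\end{thebibliography}
\end{document}
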